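\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\IZ}{\mathbb{Z}}\newcommand{\IN}{\mathbb{N}}\newcommand{\IQ}{\mathbb{Q}}\newcommand{\IF}{\mathbb{F}}
\newcommand{\CD}{\mathcal{D}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CZ}{\mathcal{Z}}\newcommand{\CC}{\mathcal{C}}
\newcommand{\eins}{\mathbf{1}}\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ue}{\approx_{\mathrm{u}}}
\newcommand{\fin}{\subset\!\!\!\subset}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\ad}{Ad}
\DeclareMathOperator{\id}{id}\DeclareMathOperator{\cd}{cd}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Pext}{Pext}\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Prim}{Prim}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diag}{diag}
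\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoreme}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{questione}{Question}

\title[Lifting group actions on $\CD$-absorbing \cstar-algebras]{Trees, exactness and the lifting of group actions on $\CD$-absorbing \cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L55, 46L35, 20E08}

\begin{document}

\begin{abstract}
Barlak and Szab\'o proved that a homomorphism from a finite group $G$ to $\Aut(A)/_{\ue}$ lifts to an action whenever $A$ is separable, absorbs $M_{|G|^\infty}$, and is unital, stable or of stable rank one. We determine all pairs of a countable group $G$ and a strongly self-absorbing \cstar-algebra $\CD$ for which such lifts exist on every separable $\CD$-absorbing \cstar-algebra. For $\CD\not\cong\CO_2$, this happens precisely when $G$ acts on a tree with finite stabilizers whose orders are invertible in $K_0(\CD)$. For $\CD=\CO_2$, it happens precisely when $G$ is exact, although every countable group has lifts on stable $\CO_2$-absorbing \cstar-algebras. No nuclearity, simplicity or UCT assumption is made. As applications, we characterize exact groups by a lifting property for actions on primitive ideal spaces, and we find an action of $\IZ^2$ on the total $K$-theory of a UCT Kirchberg algebra that does not lift.
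\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}
\noindent
Classification theorems are a rich source of automorphisms of \cstar-algebras, but they usually determine these automorphisms only up to approximate unitary equivalence. When one tries to realize a group of symmetries of an invariant, one therefore first obtains a family of automorphisms that obeys the group law approximately. The remaining step makes sense for arbitrary \cstar-algebras:

\begin{questione}
For which countable groups $G$, and under which absorption hypotheses on a separable \cstar-algebra $A$, does every homomorphism $G\to\Aut(A)/_{\ue}$ lift to an action of $G$ on $A$?
\end{questione}

Lifting problems of this kind go back at least to \cite[10.11.3]{Bla}. For certain finite groups acting on the $K$-theory of Kirchberg algebras, they were solved in \cite{BKP,Sp,Kat}. Barlak and Szab\'o \cite[2.3]{BS} gave an answer that does not depend on classification. They showed that lifts exist, and can be chosen with the Rokhlin property, if $G$ is finite, $A$ absorbs $M_{|G|^\infty}$, and $A$ is unital, stable or of stable rank one. Their theorem was applied to all unital classifiable $M_{|G|^\infty}$-absorbing \cstar-algebras in \cite[9.14]{CGSTW}, and the corresponding question for amenable groups is \cite[Problem LII]{STW}. For finite groups, the range of the invariant on UCT Kirchberg algebras is known for Rokhlin actions \cite{Izumi2} and for Rokhlin $G$-kernels \cite{GPS}. For infinite groups, the closest result we know is due to Pagliero \cite{Pag}. He lifts continuous actions of second-countable locally compact groups on $\Prim(A)$ when $A$ is separable, nuclear, stable and $\CO_2$-absorbing. By \cite{Gabe}, this answers the question for these \cstar-algebras.

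We answer the question for all absorption hypotheses given by a strongly self-absorbing \cstar-algebra in the sense of \cite{TW}.

\begin{theoreme}[\ref{main}]
Let $G$ be a countable group and $\CD$ a strongly self-absorbing \cstar-algebra. The following are equivalent:
\begin{enumerate}
\item For every separable $\CD$-absorbing \cstar-algebra $A$, every homomorphism $G\to\Aut(A)/_{\ue}$ lifts to an action.
\item The same holds for all such $A$ that are unital and nuclear.
\item Either $\CD\cong\CO_2$ and $G$ is exact, or $G$ acts on a tree with finite stabilizers and the order of each finite subgroup of $G$ is invertible in $K_0(\CD)$.
\end{enumerate}
In the second case of $(3)$, the lift can be chosen so that every finite subgroup acts with the Rokhlin property.
\end{theoreme}

For finite groups, this removes the hypothesis ``unital, stable or of stable rank one'' from the theorem of Barlak and Szab\'o, and it shows that $M_{|G|^\infty}$ is the smallest strongly self-absorbing \cstar-algebra for which their theorem holds. For the universal UHF algebra, the groups in (3) include all countable locally finite groups, and the finitely generated ones are the virtually free groups. For $\CZ$ and $\CO_\infty$, they are the free groups.

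One may hope to do better by stabilizing $A$, or by asking only for a cocycle action. Here, too, $\CO_2$ behaves differently from the other strongly self-absorbing \cstar-algebras.

\begin{theoreme}[\ref{cocycle lift}, \ref{no kernel} and \ref{Kirchberg}]
Let $G$ be a countable group.
\begin{enumerate}
\item If $A$ is separable and $\CO_2$-absorbing, then every homomorphism $G\to\Aut(A)/_{\ue}$ lifts to a cocycle action, and to an action if $A$ is stable.
\item Suppose that $\CD\not\cong\CO_2$, that $G$ is finitely presented, and that condition $(3)$ above fails. Then there are separable, nuclear, $\CD$-absorbing \cstar-algebras $A$, both unital and stable ones, with a homomorphism $G\to\Aut(A)/_{\ue}$ that does not even lift to $\Out(A)$. If $\CD$ satisfies the UCT and $K_0(\CD)\not\cong\IQ$, they can be taken to be UCT Kirchberg algebras.
\end{enumerate}
\end{theoreme}

For discrete groups, the first part extends Pagliero's theorem beyond nuclear \cstar-algebras. The main theorem shows that the unital analogue of his theorem holds exactly for exact groups, see \ref{prim}. Apart from the cases covered by the main theorem, we do not decide which groups that are not finitely presented have lifts on all stable $\CD$-absorbing \cstar-algebras when $\CD\not\cong\CO_2$.

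Several ingredients come from earlier work. The existence result for groups acting on trees is a short deduction from \cite{BS}, Izumi's uniqueness theorem \cite{Izumi} and Bass--Serre theory. For $\CO_2$, we use model actions of the kind introduced by Szab\'o \cite{Sz18} and Suzuki \cite{Suzuki}, and an averaging technique from \cite{Suzuki,GabeSzabo}; see also \cite{PS}. The necessity of the tree comes from an index computation and Dunwoody's theorem \cite{Dun}. The use of graph algebras to prescribe equivariant $K$-theoretic data follows \cite{Sp,Kat}. The necessity of exactness comes from a fixed point argument that extracts property A from a lift.

Section 1 fixes terminology and reduces the problem to unital \cstar-algebras. Section 2 treats groups acting on trees, and Section 3 treats $\CO_2$-absorbing \cstar-algebras. In Section 4 we construct the two obstructions and prove the main theorem. Section 5 contains examples, applications and the stronger counterexamples for finitely presented groups.

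\section{Preliminaries}

\begin{nota}
The following conventions are used throughout.
\begin{itemize}
\item $G$ is a countable discrete group and $\CD$ is a strongly self-absorbing \cstar-algebra. We call $A$ $\CD$-absorbing if $A\cong A\otimes\CD$.
\item $A^+$ is obtained by adjoining a new unit, even if $A$ is unital. We write $A_\infty=\ell^\infty(\IN,A)/c_0(\IN,A)$, and $\CK$ for the compact operators.
\item For $\phi,\psi:A\to B$, we write $\phi\ue\psi$ if $\psi$ is a point-norm limit of maps $\ad(u)\circ\phi$ with unitaries $u\in B^+$. An automorphism $\theta$ is approximately inner if $\theta\ue\id$.
\item $S\fin M$ means that $S$ is a finite subset of $M$, and $a=_\eps b$ means $\|a-b\|\leq\eps$. Given an action $\alpha$, an element $a$ is $(S,\eps)$-invariant if $\alpha_g(a)=_\eps a$ for all $g\in S$.
\item $\sim$ and $\precsim$ denote Murray--von Neumann equivalence and subequivalence of projections.
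\end{itemize}
\end{nota}

\begin{defi}
An \emph{approximate action} of $G$ on $A$ is a family $\beta=(\beta_g)_{g\in G}$ in $\Aut(A)$ with $\beta_g\beta_h\ue\beta_{gh}$. A \emph{lift} of $\beta$ is a family of automorphisms $\gamma_g\ue\beta_g$. It is a \emph{$G$-kernel} if $\gamma_g\gamma_h=\ad(u_{g,h})\gamma_{gh}$ for some unitaries $u_{g,h}\in\CM(A)$, that is, if it defines a homomorphism into $\Out(A)$. It is a \emph{cocycle action} if these unitaries can be chosen with $u_{1,g}=u_{g,1}=\eins$ and $\gamma_g(u_{h,k})u_{g,hk}=u_{g,h}u_{gh,k}$.
\end{defi}

\begin{rem}[cf.~\cite{PR}]\label{free}
Fix a surjection $\pi:\IF\to G$ from a countable free group, and a set-theoretic section $g\mapsto\tilde g$ with $\tilde 1=1$. The kernel $N$ of $\pi$ is free. An action $\sigma$ of $\IF$ on a unital \cstar-algebra $B$ extends to $B\rtimes_rN$ by $\sigma_t(b\lambda_n)=\sigma_t(b)\lambda_{tnt^{-1}}$, and $\sigma_n=\ad(\lambda_n)$ for $n\in N$. Hence $(\sigma_{\tilde g})_{g\in G}$ is a cocycle action on $B\rtimes_rN$, with $u_{g,h}=\lambda_{\tilde g\tilde h(\widetilde{gh})^{-1}}$.
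\end{rem}

\begin{rem}\label{ssa}
By \cite{TW,Winter}, $\CD$ is simple, nuclear, $\CZ$-absorbing, isomorphic to $\CD^{\otimes\infty}$, and either stably finite or purely infinite. It absorbs every strongly self-absorbing \cstar-algebra that it contains unitally. By \cite{DW,Winter}, $K_0(\CD)$ is a commutative ring with unit $[\eins]$, and every automorphism of $\CD$ is a point-norm limit of automorphisms $\ad(d)$ with $d$ a unitary homotopic to $\eins$. We need two well-known consequences.
\begin{enumerate}
\item If $n$ is invertible in $K_0(\CD)$, then $\CD$ absorbs $M_{n^\infty}$. Indeed, write $[\eins]=nx$. Then $x=[e]$ for a projection $e$ with $e^{\oplus n}\sim\eins$. This follows from \cite{Cuntz} in the purely infinite case, and from weak unperforation \cite{GJS} and stable rank one \cite{RorZ} in the finite case. So $M_n$, and hence $M_{n^\infty}$, embeds unitally into $\CD\cong\CD^{\otimes\infty}$.
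\item If $K_0(\CD)=0$, then $\CD$ is purely infinite and contains $\CO_2$ unitally. Hence $\CD\cong\CD\otimes\CO_2\cong\CO_2$ by \cite{KP}.
\end{enumerate}
\end{rem}

The next lemma is the reason why no assumption on units or stable rank is needed. The first paragraph of its proof is known, see \cite[5.6]{Sz21} for a stronger statement. The Rokhlin property is understood as in \cite[1.3 and 1.4]{BS}.

\begin{lemma}\label{unitization}
Let $\beta$ be an approximate action of $G$ on a separable $\CD$-absorbing \cstar-algebra $A$. If the approximate action $\beta^+\otimes\id$ on $A^+\otimes\CD$ lifts to an action, or to a cocycle action, then so does $\beta$. If the former lift is an action in which all finite subgroups have the Rokhlin property, then so is the latter.
\end{lemma}
\begin{proof}
Let $B$ be a \cstar-algebra with approximate unit $(e_i)$. For self-adjoint $h\in\CD$, the unitaries $\exp(\mathrm{i}\,e_i\otimes h)\in(B\otimes\CD)^+$ converge strictly to $\eins\otimes\exp(\mathrm{i}h)$. By \ref{ssa}, $\id_B\otimes\theta$ is therefore approximately inner for every $\theta\in\Aut(\CD)$. Apply this to $\CD\otimes\CD$, and use an isomorphism $\CD\to\CD\otimes\CD$ that is approximately unitarily equivalent to $\id\otimes\eins$. As $A$ is $\CD$-absorbing, we obtain an isomorphism $\phi:A\to A\otimes\CD$ with $\phi\ue\id_A\otimes\eins$. It satisfies $\phi^{-1}(\beta_g\otimes\id)\phi\ue\beta_g$, so it suffices to lift $\beta\otimes\id$.

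Let $\gamma$ be a lift of $\beta^+\otimes\id$. It preserves the ideal $A\otimes\CD$. Every unitary of $A^+\otimes\CD$ has the form $u(\eins\otimes d)$ with unitaries $u\in\eins+A\otimes\CD$ and $d\in\CD$, so it induces an approximately inner automorphism of $A\otimes\CD$. Thus the restriction of $\gamma$ is a lift of $\beta\otimes\id$. The Rokhlin property passes to invariant ideals: replace Rokhlin projections $p_h$ by $p_hep_h$, with $e$ far out in an approximate unit of the ideal.
\end{proof}

Two results from group theory will be used. Trees are not assumed to be locally finite, and groups act on them without inversions. For a commutative ring $R\neq0$, the condition $\cd_RG\leq1$ means that the augmentation ideal of $RG$ is a projective $RG$-module.

\begin{theorem}[see {\cite[1.1]{Dun}}]\label{Dunwoody}
One has $\cd_RG\leq1$ if and only if $G$ acts on a tree with finite stabilizers and the order of each finite subgroup of $G$ is invertible in $R$.
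\end{theorem}

\begin{theorem}[see {\cite[Section 5.1]{BO}}]\label{exactness}
The following are equivalent, and they hold for free groups.
\begin{enumerate}
\item $G$ is exact.
\item $G$ acts amenably on a compact metrizable space.
\item For all $S\fin G$ and $\eps>0$, there are $K\fin G$ and $\mu:G\to\Prob(G)$ with $\supp\mu_g\subset Kg$ and $\|\mu_{sg}-\mu_g\|_1\leq\eps$ for all $s\in S$ and $g\in G$.
\end{enumerate}
\end{theorem}

\section{An existence theorem for groups acting on trees}
\noindent
Here we glue Rokhlin actions of finite subgroups along a tree. We start from the following existence and uniqueness statement.

\begin{theorem}[see {\cite[2.3]{BS}} and {\cite[3.5]{Izumi}}]\label{finite}
Let $H$ be a finite group and $A$ a separable unital \cstar-algebra.
\begin{enumerate}
\item If $A$ absorbs $M_{|H|^\infty}$, then every approximate action of $H$ on $A$ lifts to a Rokhlin action.
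\item Two Rokhlin actions $\gamma,\gamma'$ of $H$ on $A$ with $\gamma_h\ue\gamma'_h$ for all $h$ are conjugate by an approximately inner automorphism.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{tree}
Suppose that $G$ acts on a tree with finite stabilizers, and that the order of each finite subgroup of $G$ is invertible in $K_0(\CD)$. Then every approximate action $\beta$ of $G$ on a separable $\CD$-absorbing \cstar-algebra $A$ lifts to an action in which all finite subgroups have the Rokhlin property.
\end{theorem}
\begin{proof}
By \ref{unitization}, we may assume that $A$ is unital. By \cite[I.5.4]{Serre}, $G$ is the fundamental group of a connected graph of finite groups. Fix a maximal subtree $T$ of this graph. Then there is a finite subgroup $G_v\subset G$ for each vertex $v$. For each edge $e$ from $v$ to $v'$, there are a subgroup $G_e\subset G_v$ and an element $t_e\in G$ with $t_eG_et_e^{-1}\subset G_{v'}$, where $t_e=1$ for $e\in T$. The $G_v$ and the $t_e$ generate $G$. An action of $G$ is the same as a family of actions $\gamma^v$ of the $G_v$ together with automorphisms $\tau_e$, such that $\tau_e=\id$ for $e\in T$ and
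\begin{equation}\label{edge}
\tau_e\gamma^v_h\tau_e^{-1}=\gamma^{v'}_{t_eht_e^{-1}}\qquad(h\in G_e).
\end{equation}

By \ref{ssa}(1) and \ref{finite}(1), each $\beta|_{G_v}$ lifts to a Rokhlin action $\gamma^v$. Restrictions of Rokhlin actions to subgroups are Rokhlin, as one sees by summing the Rokhlin projections over a set of coset representatives. Fix a root of $T$ and proceed by induction on the distance from it. At a new vertex $v$, let $e$ be the unique edge of $T$ leading towards the root. By \ref{finite}(2) for $G_e$, we can conjugate $\gamma^v$ by an approximately inner automorphism so that it agrees on $G_e$ with the action already fixed at the other end of $e$. This achieves \eqref{edge} for all $e\in T$.

For an edge $e\notin T$ from $v$ to $v'$, the two Rokhlin actions
\[
h\mapsto\beta_{t_e}\gamma_h^v\beta_{t_e}^{-1}\quad\text{and}\quad h\mapsto\gamma^{v'}_{t_eht_e^{-1}}
\]
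of $G_e$ are pointwise approximately unitarily equivalent. Let $\theta_e$ be an approximately inner automorphism conjugating the first to the second, and put $\tau_e=\theta_e\beta_{t_e}$. We obtain an action $\gamma$ of $G$. The relation $\gamma_g\ue\beta_g$ holds on generators, and hence on $G$. Finally, a finite subgroup of $G$ fixes a vertex of the tree, so it is conjugate into some $G_v$ and acts with the Rokhlin property.
\end{proof}

\section{Existence theorems for actions on $\CO_2$-absorbing \cstar-algebras}
\noindent
An approximate action of $G$ gives an action of the free group $\IF$, and hence a cocycle action of $G$ on a crossed product by $N$. We show that, after tensoring with a model action, this crossed product is the algebra we started with. Exactness of $G$ is needed only afterwards.

\begin{defi}[cf.~\cite{Sz18,Suzuki}]\label{model}
A \emph{model action} of a countable group $\Gamma$ is an action $\delta$ on a \cstar-algebra $C\cong\CO_2$ with the following properties.
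\begin{enumerate}
\item $(C,\delta)$ is conjugate to $(C\otimes\CO_2,\delta\otimes\id)$ and to $(C^{\otimes\infty},\delta^{\otimes\infty})$.
\item $C$ contains isometries $(s_h)_{h\in\Gamma}$ with orthogonal ranges and $\delta_g(s_h)=s_{gh}$.
\item $C$ contains $\CC(X)$ unitally and equivariantly, for some amenable compact $\Gamma$-space $X$.
\end{enumerate}
\end{defi}

The restriction of a model action to a subgroup is a model action. Every exact group has one. To see this, take $X$ as in \ref{exactness}(2), and let $\Gamma$ permute the generators of $\CO_\infty$, indexed by $\Gamma\times\IN$. The exact \cstar-algebra $(\CO_\infty\otimes\CC(X))\rtimes_r\Gamma$ embeds unitally into $\CO_2$ by \cite{KP}. The canonical unitaries then give an inner action $\delta^0$ on $\CO_2$, and we take $\delta=(\delta^0\otimes\id_{\CO_2})^{\otimes\infty}$.

\begin{rem}\label{averaging}
Fix a model action and an increasing sequence $S_n\fin\Gamma$ with union $\Gamma$. By amenability \cite[4.3.1]{BO}, there are finitely supported families $(\zeta_{n,h})_{h\in\Gamma}$ of positive elements of $\CC(X)$ with
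\[
\sum_h\zeta_{n,h}^2=\eins,\qquad\Bigl\|\sum_h(\delta_g(\zeta_{n,h})-\zeta_{n,gh})^2\Bigr\|\leq n^{-2}\quad(g\in S_n).
\]
Choose increasing finite sets $T_n\supset S_n$ containing the supports of these families. We call an element \emph{$n$-invariant} if it is $(T_n,1/n)$-invariant. For an action $\alpha:\Gamma\curvearrowright P$ on any \cstar-algebra, define
\[
\Lambda_n:P\to P\otimes C,\qquad\Lambda_n(x)=\sum_h\alpha_h(x)\otimes s_h\zeta_{n,h}.
\]
A finite sum $y=\sum_hb_h\otimes s_hf_h$ satisfies $y^*y=\sum_hb_h^*b_h\otimes f_h^*f_h$, so that $\|y\|\leq\max_h\|b_h\|\cdot\|\sum_hf_h^*f_h\|^{1/2}$. For a contraction $x\in P$, it follows that $\Lambda_n(x)$ is an $(S_n,1/n)$-invariant contraction for $\alpha\otimes\delta$. It also follows that, for every self-adjoint $n$-invariant $a\in P$,
\begin{align*}
\|\Lambda_n(x)^*\Lambda_n(x)-a\otimes\eins\|&\leq\|x^*x-a\|+1/n,\\
\|(a\otimes\eins)\Lambda_n(x)-\Lambda_n(x)\|&\leq\|ax-x\|+1/n.
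\end{align*}
\end{rem}

\begin{rem}\label{CSB}
If $p\precsim q\precsim p$ in a \cstar-algebra $E$, then $p\otimes\eins\sim q\otimes\eins$ in $E\otimes\CO_2$. Indeed, the Murray--von Neumann classes $x,y$ of these projections satisfy $2x=x$ and $y=x+z$ for some $z$. So $x+y=y$, and by symmetry $x+y=x$.
\end{rem}

\begin{lemma}\label{connect}
Let $\delta$ be a model action of $\Gamma$, let $S\fin\Gamma$ and $\eps>0$. There is $n\in\IN$ with the following property. For every action $\alpha:\Gamma\curvearrowright P$ and all $n$-invariant projections $p\sim q$ in $P$, there is an $(S,\eps)$-invariant $v\in P\otimes C$ with $v^*v=p\otimes\eins$ and $vv^*=q\otimes\eins$.
\end{lemma}
\begin{proof}
Suppose that for each $n$ there is a counterexample $p_n,q_n\in P_n$. Choose $x_n\in P_n$ with $x_n^*x_n=p_n$ and $x_nx_n^*=q_n$. Let $E$ be the fixed point algebra of $\prod_n(P_n\otimes C)/\bigoplus_n(P_n\otimes C)$. By \ref{averaging}, the sequences $(p_n\otimes\eins)$, $(q_n\otimes\eins)$ and $(\Lambda_n(x_n))$ define elements $p,q,y\in E$ with $y^*y=p$ and $qy=y$. So $p\precsim q$ in $E$, and symmetrically $q\precsim p$.

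By \ref{CSB}, $p\otimes\eins\sim q\otimes\eins$ in $E\otimes\CO_2$. This algebra maps canonically into the fixed point algebra of $\prod_n(P_n\otimes C\otimes\CO_2)/\bigoplus_n(P_n\otimes C\otimes\CO_2)$. Represent a partial isometry implementing the equivalence by a sequence, multiply its terms by $q_n$ on the left and by $p_n$ on the right, and take polar decompositions. For large $n$, we obtain an $(S,\eps)$-invariant partial isometry from $p_n\otimes\eins\otimes\eins$ to $q_n\otimes\eins\otimes\eins$. In view of \ref{model}(1), this is a contradiction.
\end{proof}

\begin{prop}\label{crossed}
Let $N$ be a countable free group with a model action $\delta$. Let $\sigma$ be an action of $N$ by approximately inner automorphisms on a separable unital \cstar-algebra $A$. Then the inclusion of $A\otimes C$ into $B=(A\otimes C)\rtimes_{\sigma\otimes\delta,r}N$ is approximately unitarily equivalent to an isomorphism.
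\end{prop}
\begin{proof}
Each $\sigma_g\otimes\delta_g$ is approximately inner. As $N$ is free, there is a unitary representation $u$ of $N$ in $(A\otimes C)_\infty\subset B_\infty$ with $u_gau_g^*=\lambda_ga\lambda_g^*$ for all $a\in A\otimes C$. Put $P=B_\infty\cap(A\otimes C)'$ and $\alpha_g=\ad(\lambda_g)|_P$. The unitaries $w_g=u_g\lambda_g^*$ lie in $P$ and satisfy $w_g\alpha_g(w_h)=w_{gh}$.

We use Connes' $2\times2$ matrix trick. The projections $e_{11}\sim e_{22}$ of $M_2(P)$ are fixed by the action $\ad(\diag(\eins,w_g))\circ\alpha_g$. So \ref{connect} gives, for each $k$, a unitary $v_k\in P\otimes C$ with
\[
(w_g\otimes\eins)(\alpha\otimes\delta)_g(v_k)=_{1/k}v_k\qquad(g\in S_k).
\]
Write $C=C_1\otimes C_2\otimes\cdots$ as in \ref{model}(1). The commuting inclusions of $P$ and $C_k$ into $B_\infty$ define a unital $*$-homomorphism $P\otimes C\to B_\infty$ that intertwines $\alpha\otimes\delta$ with $\ad(\lambda)$. Let $v_k'$ be the image of $v_k$. It commutes with $A\otimes C_1\otimes\dots\otimes C_{k-1}$, and $u_gv_k'\lambda_g^*=_{1/k}v_k'$. That is,
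\[
v_k'\lambda_gv_k'^*=_{1/k}u_g\in(A\otimes C)_\infty\qquad(g\in S_k).
\]
Choosing a suitable term of a unitary representing sequence for each $v_k'$, we find unitaries $z_k\in B$ such that
\[
\|[z_k,a]\|\to0\quad\text{and}\quad\dist(z_kbz_k^*,A\otimes C)\to0
\]
for all $a\in A\otimes C$ and all $b\in(A\otimes C)\cup\lambda(N)$. The elements $b$ with this property form a \cstar-algebra, so it holds for all $b\in B$. These are the hypotheses of the one-sided intertwining theorem \cite[2.3.5]{Rordam}, whose conclusion is the assertion.
\end{proof}

\begin{theorem}\label{cocycle lift}
Every approximate action $\beta$ of a countable group $G$ on a separable $\CO_2$-absorbing \cstar-algebra $A$ lifts to a cocycle action. If $A$ is stable, then it lifts to an action.
\end{theorem}
\begin{proof}
Use the notation of \ref{free}. By freeness, there is an action $\sigma:\IF\curvearrowright A^+$ with $\sigma_t\ue\beta^+_{\pi(t)}$ for all $t$. Let $\delta$ be a model action of $\IF$, and let $\sigma'$ be the extension of $\sigma\otimes\delta$ to $B=(A^+\otimes C)\rtimes_rN$. By \ref{crossed}, the inclusion $\iota:A^+\otimes C\to B$ is approximately unitarily equivalent to an isomorphism $\phi$. The automorphisms $\phi^{-1}\sigma'_{\tilde g}\phi$ form a cocycle action, and
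\[
\phi^{-1}\sigma'_{\tilde g}\phi\ue\phi^{-1}\sigma'_{\tilde g}\iota=\phi^{-1}\iota\circ(\sigma\otimes\delta)_{\tilde g}\ue\beta_g^+\otimes\id_C.
\]
By \ref{unitization}, $\beta$ lifts to a cocycle action $\gamma$.

By the stabilization trick \cite[3.4]{PR}, there are unitaries $W_g\in\CM(A\otimes\CK)$ such that
\begin{equation}\label{PR}
\alpha_g=\ad(W_g)\circ(\gamma_g\otimes\id_\CK)
\end{equation}
is an action. If $A$ is stable, choose isometries $r_i\in\CM(A)$ with $\sum_ir_ir_i^*=\eins$ strictly. The isomorphism $A\otimes\CK\to A$, $a\otimes e_{ij}\mapsto r_iar_j^*$, carries $\gamma_g\otimes\id$ to $\ad(\sum_ir_i\gamma_g(r_i)^*)\circ\gamma_g$. On a stable \cstar-algebra, multiplier unitaries induce approximately inner automorphisms, see \cite[1.6]{BS} or \cite[Section 3]{Gabe}. So this isomorphism carries $\alpha$ to a lift of $\beta$.
\end{proof}

To pass from $A\otimes\CK$ back to a unital algebra $A$, we need almost invariant projections. They are obtained from a scaling element in the sense of Blackadar and Cuntz \cite{BC}.

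\begin{lemma}\label{projection}
Let $\delta$ be a model action of $G$, let $A$ be unital and $\CO_2$-absorbing, and let $\alpha$ be an action of $G$ on $P=A\otimes\CK$. Put $p=\eins\otimes e_{11}$. For all $S\fin G$ and $\eps>0$, there is an $(S,\eps)$-invariant projection in $P\otimes C$ that is equivalent to $p\otimes\eins$.
\end{lemma}
\begin{proof}
There is an approximate unit of $P$ that is quasicentral for the canonical unitaries of the crossed product, and hence approximately invariant. So we can choose $n$-invariant positive contractions $a_n,c_n\in P$ with $a_np=_{1/n}p$ and $c_na_n=_{1/n}a_n$. Since $\eins\otimes(e_{11}+\dots+e_{kk})\precsim p$ for all $k$, there are contractions $x_n\in pP$ with $x_n^*x_n=_{1/n}c_n$.

Let $r_1,r_2$ be the generators of $\CO_2$. In $(P\otimes C\otimes\CO_2)_\infty$, consider the fixed elements
\[
a=(a_n\otimes\eins\otimes\eins)_n,\quad c=(c_n\otimes\eins\otimes\eins)_n,\quad y=(\Lambda_n(x_n)\otimes r_1)_n,
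\]
and the constant projection $e=p\otimes\eins\otimes r_2r_2^*$. By \ref{averaging}, $y^*y=c$ and $ay=y$. As $ca=a$ and $ae=e$, we get $cy=y$ and $ce=e$. Also $ey=0$. Hence $v=y+(\eins-c)^{1/2}$ is a fixed isometry in the unitization, and $ev=0$. So $\eins-vv^*$ is a fixed projection of the sequence algebra that dominates $e$.

Represent it by a sequence of projections. A sufficiently late term $q$ is $(S,\eps)$-invariant and satisfies $p\otimes\eins\otimes\eins\sim e\precsim q$. Every projection of $P\otimes C\otimes\CO_2$ is subequivalent to $p\otimes\eins\otimes\eins$. The claim now follows from \ref{CSB} and \ref{model}(1).
\end{proof}

\begin{theorem}\label{exact lift}
If $G$ is exact, then every approximate action $\beta$ of $G$ on a separable $\CO_2$-absorbing \cstar-algebra $A$ lifts to an action.
\end{theorem}
\begin{proof}
Put $B=A^+\otimes\CO_2$. By \ref{cocycle lift}, $\beta^+\otimes\id$ lifts to a cocycle action $\gamma$ on $B$. Let $\alpha$ be the action on $P=B\otimes\CK$ given by \eqref{PR}, and put $p=\eins\otimes e_{11}$. Let $\delta$ be a model action of $G$. We regard $P\subset P\otimes C\subset P\otimes C\otimes C$, and write $\alpha'=\alpha\otimes\delta\otimes\delta$.

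Choose $n_1<n_2<\cdots$ such that $n_k$ satisfies \ref{connect} for $(S_k,2^{-k})$. By \ref{projection}, there are $n_k$-invariant projections $q_k\sim p$ in $P\otimes C$. By \ref{connect}, there are $(S_k,2^{-k})$-invariant elements $v_k\in P\otimes C\otimes C$ with $v_k^*v_k=q_k$ and $v_kv_k^*=q_{k+1}$. Choose $V_1$ with $V_1^*V_1=p$ and $V_1V_1^*=q_1$, and put $V_{k+1}=v_kV_k$. For $g\in S_k$,
\[
V_{k+1}^*\alpha'_g(V_{k+1})=V_k^*v_k^*\alpha_g'(v_k)\alpha_g'(V_k)=_{2^{-k}}V_k^*\alpha'_g(V_k).
\]
So $w_g=\lim_kV_k^*\alpha_g'(V_k)$ exists in norm. We have $w_1=p$ and $w_g^*=\alpha_g'(w_{g^{-1}})$. Since $\|\alpha_g'(q_k)-q_k\|\to0$, we also have
\[
w_g\alpha_g'(w_h)=\lim_kV_k^*\alpha_g'(q_k)\alpha_{gh}'(V_k)=w_{gh}.
\]
In particular, $w_gw_g^*=p$ and $w_g^*w_g=\alpha_g'(p)$. Therefore $x\mapsto w_g\alpha_g'(x)w_g^*$ is an action on the corner $p(P\otimes C\otimes C)p=B\otimes C\otimes C$. It equals $\ad(w_gW_gp)\circ(\gamma_g\otimes\delta_g\otimes\delta_g)$, where $w_gW_gp$ is a unitary of this corner. So it is a lift of $\beta^+\otimes\id_{\CO_2\otimes C\otimes C}$. As $\CO_2\otimes C\otimes C\cong\CO_2$, we conclude with \ref{unitization}.
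\end{proof}

\section{Obstructions to the existence of lifts}
\noindent
We now attach two cocycle actions to each countable group. If the first lifts to an action, then the group is exact. If the second does, then the group acts on a tree.

\begin{theorem}\label{exact necessary}
There is a cocycle action $\beta$ of $G$ on a separable, unital, nuclear, $\CD$-absorbing \cstar-algebra $A$ that lifts to an action only if $G$ is exact.
\end{theorem}
\begin{proof}
Use the notation of \ref{free}, and embed $\IF$ into the free group $\IF_2$ of rank two. Then $\IF$ acts amenably on the compactification $Y=\IF_2\cup\partial\IF_2$, see \cite[Chapter 5]{BO}, and the points of $\IF$ are isolated in $Y$. Let $W=[-1,1]^{G\times\IF}$. We write its points as families $w=(w_s)_{s\in G}$ of functions on $\IF$, and let $\IF$ act by $(rw)_s(t)=w_s(tr)$. Give $Z=Y\times W$ the diagonal action, and put
\[
A=(\CC(Z)\rtimes_rN)\otimes\CD.
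\]
This algebra is nuclear by amenability. Let $\beta$ be the cocycle action of \ref{free}, tensored with $\id_\CD$. Define $f_s\in\CC(Z)$ by $f_s(y,w)=w_s(1)$, and put $z_{t,w}=(t,tw)\in Z$ for $t\in\IF$. Then $f_s(z_{t,w})=w_s(t)$.

Suppose that $\beta$ lifts to an action $\gamma$. Let $S\fin G$ and $\eps>0$. We verify \ref{exactness}(3) in three steps.

\emph{Step 1: Probability measures on the cosets of $N$.}
Fix a state of $\CD$. For $w\in W$, let $\phi_w$ be its tensor product with the state of $\CC(Z)\rtimes_rN$ given by the canonical expectation followed by evaluation at $(1,w)$. Put $\phi_{g,w}=\phi_w\circ\gamma_g^{-1}$. This state depends weak-$*$ continuously on $w$. As $\gamma$ is an action,
\begin{equation}\label{states}
\phi_{sg,w}=\phi_{g,w}\circ\gamma_s^{-1}.
\end{equation}
For an $N$-invariant open set $U\subset Z$, let $I_U\subset A$ be the ideal generated by $\CC_0(U)$. An approximate unit of $\CC_0(U)$ is one for $I_U$. So the measure on $Z$ defined by a state $\phi$ of $A$ gives $U$ the mass $\|\phi|_{I_U}\|$. Approximately unitarily equivalent automorphisms act in the same way on ideals, and hence $\gamma_g^{-1}(I_U)=I_{\tilde g^{-1}U}$. It follows that
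\[
\|\phi_{g,w}|_{I_U}\|=\begin{cases}1&\text{if }z_{\tilde g,w}\in U,\\0&\text{otherwise.}\end{cases}
\]
The $N$-orbit $O_{g,w}=\{z_{t,w}:\pi(t)=g\}$ of $z_{\tilde g,w}$ is relatively closed in the invariant open set $U=\pi^{-1}(g)\times W$. Applying the formula to $U$ and to $U\setminus O_{g,w}$, we see that the measure of $\phi_{g,w}$ is concentrated on $O_{g,w}$. Thus
\[
\phi_{g,w}(f)=\sum_{t\in\pi^{-1}(g)}m_{g,w}(t)f(z_{t,w})\qquad(f\in\CC(Z)),
\]
where $m_{g,w}(t)=\phi_{g,w}(1_{\{t\}\times W})$ defines a probability measure on $\pi^{-1}(g)$. The map $w\mapsto m_{g,w}$ is pointwise continuous, and hence $\ell^1$-continuous. The formula also shows that $\phi_{g,w}$ vanishes on the ideal $I_{g,w}$ that belongs to $Z\setminus\overline{O_{g,w}}$.

\emph{Step 2: An estimate for slowly varying $w$.}
We claim that there are $T\fin N$ and $0<\eta\leq\eps$ such that, if $w\in W$ satisfies
\begin{equation}\label{slow}
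|w_s(rt)-w_s(t)|\leq\eta\qquad(s\in S,\ r\in T,\ t\in\IF),
\end{equation}
then for all $s\in S$ and $g\in G$,
\begin{equation}\label{compare}
\Bigl|\sum_tm_{sg,w}(t)w_s(t)-\sum_tm_{g,w}(t)w_s(\tilde st)\Bigr|\leq4\eps.
\end{equation}
It suffices to find $T$ and $\eta$ for a single $s\in S$. Put $f=\beta_s^{-1}(f_s)$, so that $f(z_{t,w})=w_s(\tilde st)$. Choose a unitary $u\in A$ with $\gamma_s^{-1}(f_s)=_\eps ufu^*$. Choose $L\fin N$ and $a_n\in\CC(Z)\otimes\CD$ with $u=_\eps\sum_{n\in L}a_n\lambda_n$. Take $T=\tilde sL\tilde s^{-1}$, and take $\eta\leq\eps$ with $\eta\sum_n\|a_n\|\leq\eps$.

If \eqref{slow} holds, then the norm of $[\lambda_n,f]$ modulo $I_{g,w}$ is at most
\[
\sup_{t\in\pi^{-1}(g)}|w_s(\tilde snt)-w_s(\tilde st)|\leq\eta\qquad(n\in L).
\]
The $a_n$ commute with $f$, so the norm of $[u,f]$ modulo $I_{g,w}$ is at most $3\eps$. By \eqref{states}, we get $|\phi_{sg,w}(f_s)-\phi_{g,w}(f)|\leq4\eps$, which is \eqref{compare}.

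\emph{Step 3: Choosing $w$ by a fixed point argument.}
Apply \ref{exactness}(3) to $\IF$ and push the measures forward along $\pi$. This gives $K\fin G$ and $\nu:\IF\to\Prob(G)$ with $\supp\nu_t\subset K\pi(t)$ and $\|\nu_{rt}-\nu_t\|_1\leq\eta$ for all $t\in\IF$ and $r\in T\cup\{\tilde s:s\in S\}$.

Let $\Omega=[-1,1]^{G\times G\times G}$, with points written as families $b=(b_{s,k})_{s,k\in G}$ in the unit ball of $\ell^\infty(G)$. Define
\[
w(b)_s(t)=\langle\nu_t,b_{s,\pi(t)}\rangle,\qquad\mu_g^b=\sum_{t\in\pi^{-1}(g)}m_{g,w(b)}(t)\,\nu_t\in\Prob(G).
\]
Both $w(b)\in W$ and $\mu_g^b$ depend continuously on $b$, and $\supp\mu_g^b\subset Kg$. Since $T\subset N$, every $w(b)$ satisfies \eqref{slow}. For $w=w(b)$, the first sum in \eqref{compare} equals $\langle\mu_{sg}^b,b_{s,sg}\rangle$, and the second is within $\eta$ of $\langle\mu_g^b,b_{s,sg}\rangle$. Therefore
\begin{equation}\label{pairing}
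|\langle\mu_{sg}^b-\mu_g^b,b_{s,sg}\rangle|\leq5\eps\qquad(b\in\Omega,\ s\in S,\ g\in G).
\end{equation}
Let $\chi:\mathbb R\to[-1,1]$ be the nearest point retraction. Define a continuous map $\Theta:\Omega\to\Omega$ by
\[
\Theta(b)_{s,sg}(h)=\chi\bigl(b_{s,sg}(h)+\mu_{sg}^b(h)-\mu_g^b(h)\bigr)\qquad(s,g,h\in G).
\]
By the Schauder--Tychonoff theorem, $\Theta$ has a fixed point $b$. At this point, $b_{s,sg}(h)$ is the sign of $\mu_{sg}^b(h)-\mu_g^b(h)$ whenever the latter is non-zero. So \eqref{pairing} says that $\|\mu_{sg}^b-\mu_g^b\|_1\leq5\eps$ for all $s\in S$ and $g\in G$. Hence $G$ is exact.
\end{proof}

The second obstruction is $K$-theoretic. We first isolate its algebraic part.

\begin{nota}
For a commutative ring $R$, let $R[G\times G]$ be the free $R$-module on $G\times G$ with the diagonal left action of $G$. It is a free $RG$-module. Define
\[
\partial:R[G\times G]\to RG,\qquad\partial(x_0,x_1)=x_1-x_0.
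\]
A map $c:G\to R[G\times G]$ is a \emph{section} if $\partial c(g)=g-1$ for all $g$. For a map $c$ from $G$ to any $G$-module, write $\Delta c(g,h)=c(g)+gc(h)-c(gh)$. The map $c$ is a \emph{derivation} if $\Delta c=0$.
\end{nota}

\begin{lemma}\label{section}
Let $R\neq0$. If some section is a derivation, then $\cd_RG\leq1$. If $G$ is finitely presented, it suffices that for each $F\fin G$ there is a section $c$ with $\Delta c=0$ on $F\times F$.
\end{lemma}
\begin{proof}
A derivation $c$ defines an $RG$-linear map $g-1\mapsto c(g)$ on the augmentation ideal. If $c$ is a section, this map is a right inverse of $\partial$, so the augmentation ideal is projective.

For the second claim, fix a finite presentation. Let $F$ contain $1$, the generators, their inverses and all initial segments of the relators. For $c$ as in the statement, the elements $(c(x),x)\in R[G\times G]\rtimes G$, with $x$ a generator, satisfy the relations. So there is a derivation $c'$ that agrees with $c$ on the generators. The derivations $\partial c'$ and $g\mapsto g-1$ agree on the generators, and hence $c'$ is a section.
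\end{proof}

\begin{lemma}\label{graph}
There are a separable unital nuclear \cstar-algebra $A_0$ with exactly one non-trivial ideal $J_0$, and a cocycle action $\beta$ of $G$ on $A_0$, with the following properties.
\begin{enumerate}
\item $J_0$ and $Q_0=A_0/J_0$ are UCT Kirchberg algebras with free $K$-groups, and $K_1(J_0)=0$.
\item There are $G$-equivariant identifications $K_0(J_0)=\IZ G$ and $K_1(Q_0)=\IZ[G\times G]$ under which the index map is $\partial$.
\item $[\eins_{Q_0}]=0$, and $1\in\IZ G$ is mapped to $-[\eins_{A_0}]$ in $K_0(A_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the following graph. Its vertices are $v_g$ for $g\in G$, and $z_x,w_{x,0},w_{x,1}$ for $x=(x_0,x_1)\in G\times G$.
\begin{itemize}
\item Each $v_g$ emits countably infinitely many edges to each $v_h$.
\item Each $z_x$ emits countably infinitely many edges to each vertex.
\item Each $w_{x,i}$ emits a loop $l_{x,i}$, an edge $a_{x,i}$ to $z_x$, and an edge to $v_{x_i}$.
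\end{itemize}
Left translation defines an action $\alpha$ of $G$ on the graph algebra $\mathrm C^*(E)$, for which we use the convention $s_e^*s_e=p_{r(e)}$. The graph satisfies Condition (K). Its only non-trivial hereditary saturated set is $H=\{v_g:g\in G\}$, and there are no breaking vertices. By \cite{DT}, $\mathrm C^*(E)$ has exactly one non-trivial ideal $I$. This ideal is Morita equivalent to the algebra of the subgraph on $H$, the quotient is $\mathrm C^*(E\setminus H)$, and both are UCT Kirchberg algebras.

We use the description of the six-term sequence in \cite{CET}. For a graph algebra, $K_0$ and $K_1$ are the cokernel and kernel of the map $v\mapsto\sum_{s(e)=v}r(e)-v$, from the free abelian group on the regular vertices to that on all vertices. The index map is the resulting connecting map. In our case the regular vertices are the $w_{x,i}$, and $w_{x,i}\mapsto z_x+v_{x_i}$. So $K_1(I)=0$, and $K_0(I)$ is free on the $v_g$. For the quotient, $K_0$ is free on the $w_{x,i}$, the classes of the $z_x$ vanish, and $K_1$ is free on the elements $w_{x,1}-w_{x,0}$, which have index $v_{x_1}-v_{x_0}$. Concretely, $w_{x,1}-w_{x,0}$ is represented by
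\[
s_{l_{x,0}}+s_{l_{x,1}}^*+s_{a_{x,0}}s_{a_{x,1}}^*,
\]
a unitary in the corner of the quotient given by $p_{w_{x,0}}+p_{w_{x,1}}$. The action $\alpha$ permutes all these bases by translation.

In $K_0(\mathrm C^*(E))$, we have $[p_{z_x}]=-[p_{v_{x_0}}]=-[p_{v_{x_1}}]$ for all $x$. So all $p_{z_x}$ have the class $-[p_{v_1}]$. They are full and properly infinite, and hence mutually equivalent \cite[4.1.4]{Rordam}. Put $p=p_{z_{(1,1)}}$, and choose $y_g$ with $y_gy_g^*=p$, $y_g^*y_g=\alpha_g(p)$ and $y_1=p$. Let $A_0=p\mathrm C^*(E)p$, $J_0=pIp$ and $\beta_g(a)=y_g\alpha_g(a)y_g^*$. This is a cocycle action with $u_{g,h}=y_g\alpha_g(y_h)y_{gh}^*$. The inclusion of the full corner identifies the two six-term sequences and intertwines the maps induced by $\beta_g$ and $\alpha_g$.
\end{proof}

\begin{lemma}\label{index}
Put $A=A_0\otimes\CD$, $Q=Q_0\otimes\CD$ and $R=K_0(\CD)$. For every lift $\gamma$ of $\beta\otimes\id_\CD$, there is a section $c:G\to R[G\times G]$ with the following property. If $\gamma_g\gamma_h=\ad(u)\gamma_{gh}$ for a unitary $u\in A$ whose class in $K_1(Q)$ vanishes, then $\Delta c(g,h)=0$.
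\end{lemma}
\begin{proof}
Put $J=J_0\otimes\CD$. This is the only non-trivial ideal of $A$, so all automorphisms preserve it. By the K\"unneth formula,
\[
K_0(J)=RG,\qquad K_1(Q)=R[G\times G]\oplus\bigl(K_0(Q_0)\otimes K_1(\CD)\bigr)
\]
as $G$-modules, and $\gamma_g$ acts on both groups as $g$. Let $\rho$ be the projection of $K_1(Q)$ onto the first summand. Since $K_1(J_0)=0$, the index map $K_1(Q)\to K_0(J)$ is $\partial\circ\rho$.

We extend the index to matrices $V\in M_{m,n}(Q)$ with $V^*V=\eins_n$ and $VV^*=\eins_m$. The infinite block diagonal matrix $\diag(V,\eins,\eins,\dots)$ is a unitary in $\CM(A\otimes\CK)/(J\otimes\CK)$. Let $\ind(V)\in K_0(J)$ be its index. This is additive under products, natural under automorphisms of $A$, and equal to the usual index if $m=n$. Modulo $A\otimes\CK$, the matrix is a power of the unilateral shift. So the image of $\ind(V)$ in $K_0(A)$ is $(n-m)[\eins_A]$.

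As $Q_0$ is a Kirchberg algebra with $[\eins]=0$, there are isometries $s_1,s_2\in Q$ with $s_1s_1^*+s_2s_2^*=\eins$. Put $s=(s_1,s_2)\in M_{1,2}(Q)$ and $\xi=\ind(s)\in RG$. By \ref{graph}(3), $\xi+1$ vanishes in $K_0(A)$. Hence $\xi+1$ is the index of some $\eta\in K_1(Q)$. For $\theta\in\Aut(A)$, define
\[
\kappa(\theta)=\theta_*\eta-\eta-[\theta(s)s^*]\in K_1(Q).
\]
From $\theta\theta'(s)s^*=\theta(\theta'(s)s^*)\cdot\theta(s)s^*$, we obtain
\[
\kappa(\theta\theta')=\kappa(\theta)+\theta_*\kappa(\theta').
\]
If $u\in A$ is a unitary with image $\bar u\in Q$, then
\[
\kappa(\ad(u))=-[\bar u(s_1\bar u^*s_1^*+s_2\bar u^*s_2^*)]=[\bar u].
\]
So $c(g)=\rho(\kappa(\gamma_g))$ has the asserted property. It is a section, because
\[
\partial c(g)=(g-1)(\xi+1)-(g\xi-\xi)=g-1.\qedhere
\]
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $G$ be a countable group and $\CD$ a strongly self-absorbing \cstar-algebra. The following are equivalent:
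\begin{enumerate}
\item Every approximate action of $G$ on a separable $\CD$-absorbing \cstar-algebra lifts to an action.
\item Every approximate action of $G$ on a separable, unital, nuclear, $\CD$-absorbing \cstar-algebra lifts to an action.
\item Either $\CD\cong\CO_2$ and $G$ is exact, or $G$ acts on a tree with finite stabilizers and the order of each finite subgroup of $G$ is invertible in $K_0(\CD)$.
\end{enumerate}
In the second case of $(3)$, the lift can be chosen so that every finite subgroup acts with the Rokhlin property.
\end{theorem}
\begin{proof}
The implication $(3)\Rightarrow(1)$ and the last sentence are \ref{tree} and \ref{exact lift}, and $(1)\Rightarrow(2)$ is clear. Assume (2). Then $G$ is exact by \ref{exact necessary}, which settles the case $\CD\cong\CO_2$. Otherwise $R=K_0(\CD)\neq0$ by \ref{ssa}(2). Lift $\beta\otimes\id$ on $A_0\otimes\CD$ to an action. Then \ref{index} gives a section that is a derivation, and (3) follows from \ref{section} and \ref{Dunwoody}.
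\end{proof}

\section{Examples and applications}
\noindent
We begin with some special cases of \ref{main}, and then strengthen its negative part for finitely presented groups.

\begin{example}
Say that $(G,\CD)$ has the lifting property if \ref{main}(1) holds.
\begin{enumerate}
\item For finite $G$, it holds if and only if $\CD$ absorbs $M_{|G|^\infty}$.
\item For $\CD=\CZ$ and $\CD=\CO_\infty$, it holds if and only if $G$ acts freely on a tree, that is, if and only if $G$ is free.
\item It holds for $\mathrm{SL}_2(\IZ)$ and $M_{6^\infty}$. It holds for every countable locally finite group and the universal UHF algebra.
\item For $\IZ^2$ and for $\IQ$, it holds only if $\CD\cong\CO_2$.
\end{enumerate}
Let $A$ be a unital, simple, separable, nuclear, $\CD$-absorbing \cstar-algebra satisfying the UCT. By \cite{CGSTW}, $\Aut(A)/_{\ue}$ is the automorphism group of the total invariant $\underline KT_u(A)$. So every action of $G$ on $\underline KT_u(A)$ lifts when $(G,\CD)$ has the lifting property. This extends \cite[9.14]{CGSTW} to these infinite groups.
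\end{example}

\begin{cor}\label{prim}
A countable group $G$ is exact if and only if, for every separable, unital, nuclear, $\CO_2$-absorbing \cstar-algebra $A$, every action of $G$ on $\Prim(A)$ by homeomorphisms is induced by an action on $A$.
\end{cor}
\begin{proof}
By Kirchberg's $\CO_2$-stable classification \cite{Gabe}, the natural map from $\Aut(A)/_{\ue}$ to the homeomorphism group of $\Prim(A)$ is an isomorphism for such $A$. Now apply \ref{main}.
\end{proof}

\begin{rem}\label{stabilize}
Let $\beta$ be an approximate action on a unital \cstar-algebra $A$. If $\beta\otimes\id_\CK$ lifts to a $G$-kernel $\gamma$, then $\beta$ also lifts to a $G$-kernel. Indeed, after inner perturbations, each $\gamma_g$ fixes $e=\eins\otimes e_{11}$. The unitaries $u_{g,h}$ then commute with $e$, and the unitaries witnessing $\gamma_g\ue\beta_g\otimes\id$ commute with $e$ asymptotically. So we can cut down by $e$. Consequently, the next two theorems also hold with ``stable'' in place of ``unital''.
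\end{rem}

\begin{theorem}\label{no kernel}
Let $\CD\not\cong\CO_2$ and $R=K_0(\CD)$, and let $G$ be finitely presented with $\cd_RG>1$. Then some approximate action of $G$ on a separable, unital, nuclear, $\CD$-absorbing \cstar-algebra does not lift to a $G$-kernel.
\end{theorem}
\begin{proof}
With $(A_0,\beta)$ as in \ref{graph}, put $B=(\bigoplus_{k\in\IN}A_0)^+\otimes\CD$ and $\beta_g'=(\bigoplus_k\beta_g)^+\otimes\id$. Unitaries of the form $(u,\dots,u,\eins,\eins,\dots)$ show that $\beta'$ is an approximate action. Suppose that it lifts to a $G$-kernel $\gamma$ with unitaries $u_{g,h}\in B$.

On the $k$-th summand $A_0\otimes\CD$, $\gamma$ restricts to a lift of $\beta\otimes\id$. Let $c_k$ be the section given by \ref{index}. For fixed $g,h$, the $k$-th components of $u_{g,h}$ converge to $\eins\otimes d$ for some unitary $d\in\CD$. Its class in $K_1(Q_0\otimes\CD)$ is $[\eins_{Q_0}]\otimes[d]=0$. Hence $\Delta c_k(g,h)=0$ for all large $k$. This contradicts \ref{section}.
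\end{proof}

When some prime is not invertible in $K_0(\CD)$ and $\CD$ satisfies the UCT, the same obstruction appears for simple \cstar-algebras, in the difference between $KK$ and $KL$.

\begin{theorem}\label{Kirchberg}
In the situation of \ref{no kernel}, assume that $\CD$ satisfies the UCT and that $R\not\cong\IQ$. Then the \cstar-algebra can be taken to be a unital UCT Kirchberg algebra.
\end{theorem}
\begin{proof}
By \cite[Section 5]{TW}, $K_1(\CD)=0$ and $R$ is a subring of $\IQ$. By \ref{Dunwoody} and the assumption $R\neq\IQ$, there is a prime $p$, not invertible in $R$, with $\cd_{\IZ/p}G>1$. Put $P=\IZ[G\times G]$ and $L=\ker\partial\subset P$. Define $G$-modules
\[
F_n=L+p^nP,\qquad F=\bigoplus_{n\geq1}F_n,\qquad M=F/\theta F,
\]
where $\theta$ multiplies the $n$-th summand by $p^{2n}$. Let $T=\IZ[1/p]/\IZ$.

Since $F$ is free abelian, $\Ext(T,F)$ is naturally the $p$-adic completion $\hat F$. It consists of those $(x_n)\in\prod_n\hat F_n$ such that, for each $k$, one has $x_n\in p^k\hat F_n$ for almost all $n$. By right exactness and \cite[53.3]{Fuchs},
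\[
X:=\Ext(T,M)=\hat F/\theta\hat F,\qquad X_0:=\Pext(T,M)=\bigcap_kp^kX.
\]
Consider the section $d(g)=(1,g)\in P$. Then $\omega=\Delta d$ takes values in $L$. Since $p^{2n}d(g)\in p^nF_n$, the sequence $x(g)=(p^{2n}d(g))_n$ lies in $\hat F$. Splitting off finitely many coordinates shows that $\Delta x(g,h)=(p^{2n}\omega(g,h))_n$ lies in $\theta\hat F+p^k\hat F$ for every $k$. So $x$ induces a derivation $\bar x:G\to X/X_0$.

We claim that $\bar x$ does not lift to a derivation into $X$. Such a lift would be represented by $x-x'$, where $x'(g)\in\theta\hat F+p^k\hat F$ for all $k$. Taking $k=2n$, we can write the $n$-th coordinate of $x'(g)$ as $p^{2n}y_n(g)$ with $y_n(g)\in\hat F_n$. The derivation identity says that
\[
\bigl(p^{2n}(\omega-\Delta y_n)(g,h)\bigr)_n\in\theta\hat F.
\]
As $\hat F_n$ is torsion-free, $(\omega-\Delta y_n)(g,h)\in p\hat F_n$ for almost all $n$. The inclusion $F_n\subset P$ induces an equivariant map $\rho_n:\hat F_n\to P/pP$ with $\partial\rho_n=0$. Hence the maps $c_n=d-\rho_ny_n$ are sections over $\IZ/p$, and for fixed $g,h$ we have $\Delta c_n(g,h)=0$ for almost all $n$. This contradicts \ref{section} and proves the claim.

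Let $A$ be the unital UCT Kirchberg algebra with $(K_0(A),[\eins],K_1(A))=(T,0,M)$. Both groups are $p$-groups, so tensoring with $R$ does not change them. By Kirchberg--Phillips classification \cite[Chapter 8]{Rordam}, $A\cong A\otimes\CD$ and $\Aut(A)/_{\ue}\cong KL(A,A)^{-1}$. Moreover, $A$ is $KK$-equivalent to a direct sum of algebras with $K$-theory $(T,0)$ and $(0,M)$, and $\Ext(M,T)=0$ because $T$ is divisible. By the UCT \cite[23.11]{Bla}, the elements of $KK(A,A)^{-1}$ that act trivially on $K_0(A)$ thus form, under composition, the group $X\rtimes\Aut(M)$. It is the preimage of the subgroup $(X/X_0)\rtimes\Aut(M)$ of $KL(A,A)^{-1}$.

The derivation $\bar x$ and the action of $G$ on $M$ define a homomorphism $G\to KL(A,A)^{-1}$, and hence an approximate action on $A$. Inner automorphisms are trivial in $KK$. So a lift to a $G$-kernel would lift $\bar x$ to a derivation into $X$, which is impossible.
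\end{proof}

\begin{rem}
For $A$ as in this proof, $KL(A,A)^{-1}$ is the automorphism group of the total $K$-theory of $A$, by \cite{DL}. Take $\CD=\CO_\infty$. Then every finitely presented group that is not free, for instance $\IZ^2$, has a unit-preserving action on the total $K$-theory of some unital UCT Kirchberg algebra that is not induced by an action on the algebra. In particular, the lifts of actions on the total invariant considered in \cite[Problem LII]{STW} need not exist, even for torsion-free abelian groups.
\end{rem}

\end{document}
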